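\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\BB}{\mathcal B}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\sub}[1]{\par\medskip\noindent{\bf #1.}\ }
\newenvironment{claim}[1]{\par\medskip\noindent{\bf #1.}\ \itshape}{\par\medskip}

\title{Uniqueness of Gibbs measures for weak many-body interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a translation invariant interaction $\Phi$ on $\ZZ^d$, let $\|\Phi\|_\alpha=\sum_{X\ni 0}|X|^\alpha \sup|\Phi_X|$. By Dobrushin's theorem, the Gibbs measure is unique when $\|\Phi\|_1$ is small. We prove that smallness of $\|\Phi\|_\alpha$ forces uniqueness if and only if $\alpha\ge 1/2$. In one direction, the factor $|X|-1$ in the Dobrushin--Simon condition can be replaced by $\sqrt{|X|-1}$, with the same optimal constant. In the other, we construct an interaction of $\pm1$ spins on $\ZZ$ that has $\|\Phi\|_\alpha<\infty$ for all $\alpha<1/2$ and more than one Gibbs measure at every temperature. For translation invariant Gibbs measures no weight is needed: there is at most one as soon as $\|\Phi\|_0<\ln(3/2)$. This follows from a Poincar\'e inequality whose constant depends neither on the number of spins nor on the sizes of the interacting sets. The inequality also gives differentiability of the pressure and a polynomial time randomized approximation of partition functions with interactions of unbounded arity.
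\end{abstract}

\maketitle

\section{Gibbs measures of many-body interactions}

\sub{(1.1) Interactions and Gibbs measures}
Let $V$ be a finite or countable set of \emph{sites}, with a probability space $(\Omega_i,\mu_i)$ for each $i\in V$. A \emph{configuration} is a point $\sigma\in\prod_i\Omega_i$, and its coordinates $\sigma_i$ are \emph{spins}. Functions of configurations are real, measurable and, unless we say otherwise, bounded. We write $\|f\|=\sup|f|$ and
$$\delta_i(f)=\sup\bigl\{|f(\sigma)-f(\sigma')|:\ \sigma_j=\sigma'_j \text{ for all } j\ne i\bigr\}\ \le\ 2\|f\|.$$
An \emph{interaction} $\Phi$ assigns to each finite non-empty $X\subset V$ a function $\Phi_X$ of the spins in $X$, so that $\sum_{X\ni i}\|\Phi_X\|<\infty$ for every $i$.

If $V$ is finite, we put $\mu=\prod_i\mu_i$ and
$$H=\sum_X\Phi_X,\qquad Z=\int e^H\,d\mu,\qquad \langle f\rangle_\Phi=\frac1Z\int fe^H\,d\mu .$$
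The \emph{Gibbs measure} is $Z^{-1}e^H\mu$, and $\Var_\Phi$, $\Cov_\Phi$ refer to it. For a general $V$, a finite $\Lambda\subset V$ and a configuration $\omega$ outside of $\Lambda$, we define an interaction on $\Lambda$ by
$$\Phi^{\Lambda,\omega}_Y=\sum_{X:\ X\cap\Lambda=Y}\Phi_X(\,\cdot\,,\omega)\qquad\text{for}\quad \emptyset\neq Y\subset\Lambda .$$
A probability measure is a \emph{Gibbs measure} of $\Phi$ if for each finite $\Lambda$, given that the configuration outside of $\Lambda$ is $\omega$, the spins in $\Lambda$ follow the Gibbs measure of $\Phi^{\Lambda,\omega}$. Gibbs measures exist when the spaces $\Omega_i$ are finite, see \cite{Ge11} for this and for the general theory.

For $\alpha\ge0$, let
$$\|\Phi\|_\alpha=\sup_{i\in V}\sum_{X\ni i}|X|^\alpha\|\Phi_X\| .$$
When $V=\ZZ^d$ and all sites carry the same probability space, the translation invariant interactions with $\|\Phi\|_\alpha<\infty$ form a Banach space $\BB_\alpha$. The largest of these, the space $\BB_0$ of \emph{absolutely summable} interactions, is the standard setting for Gibbs measures. Raising the temperature amounts to scaling $\Phi$ towards $0$, and one expects a single phase at high temperature. We are thus led to the following question.

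\smallskip
\emph{For which $\alpha$ is the Gibbs measure unique for all $\Phi$ in a neighborhood of $0$ in $\BB_\alpha$?}
\smallskip

Dobrushin's theorem \cite{Do68}, in the form given by Simon \cite{Si79}, guarantees uniqueness when
\begin{equation}
\sup_{i}\sum_{X\ni i}(|X|-1)\,\|\Phi_X\|<1, \tag{1.1.1}
\end{equation}
which covers $\alpha\ge1$. No weight is needed if each $\Phi_X$ is a multiple of $\prod_{i\in X}\sigma_i$, with spins in $\{0,1\}$ \cite{GM68} or in $\{-1,1\}$ \cite{Is76}. This does not help for a general $\Phi_X$, whose expansion into monomials may cost a factor exponential in $|X|$. We refer to \cite{EF89} and Section 2.6.7 of \cite{E+93} for a comparison of these spaces. As far as we know, the question has been open for every $0\le\alpha<1$, even if one counts only translation invariant Gibbs measures.

The next two theorems show that the answer is $\alpha\ge1/2$.

\begin{claim}{(1.2) Theorem}
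Let $\Phi$ be an interaction on a countable set $V$ such that
$$\kappa=\frac12\,\sup_{i}\sum_{X\ni i}\sqrt{|X|-1}\ \delta_i(\Phi_X)\ <\ 1 .$$
Then $\Phi$ has at most one Gibbs measure. In particular, this is so if
\begin{equation}
\sup_{i}\sum_{X\ni i}\sqrt{|X|-1}\ \|\Phi_X\|<1 . \tag{1.2.1}
\end{equation}
\end{claim}

Condition (1.2.1) follows from (1.1.1), and also from $\|\Phi\|_{1/2}<1$. The constant $1$ cannot be increased. Indeed, for the critical Ising model on the $\Delta$-regular tree the sum in (1.2.1) is $\Delta\operatorname{artanh}\frac1{\Delta-1}$, which tends to $1$.

\begin{claim}{(1.3) Theorem}
Let $d\geq 1$ and let the spins take values in $\{-1,1\}$, with the uniform measure. There is a translation invariant interaction $\Phi$ on $\ZZ^d$ such that $\|\Phi\|_\alpha<\infty$ for all $0\le\alpha<1/2$ and $\beta\Phi$ has at least two Gibbs measures for every $\beta>0$.
\end{claim}

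\sub{(1.4) Where the square root comes from}
We prove Theorem 1.2 with an idea of Barvinok and Regts \cite{BR19}, which in turn builds on \cite{Ba17}. They show that $e^p$ has a non-zero integral over a torus if each monomial of the Laurent polynomial $p$ involves at most $c$ variables and, for each variable, the absolute values of the coefficients of the monomials containing it sum to at most $0.56/\sqrt c$. Their argument alternates between two estimates, one for the effect of changing a term and one for the effect of changing a variable. The square root appears because each variable of a term costs only a factor $\cos(\theta/2)$, a loss of second order in the relevant angle $\theta$. Barvinok \cite{Ba24} extended this to general product spaces.

For interacting sets of bounded size, the square root is therefore due to these papers. When the sizes are unbounded, the losses multiply to a factor exponential in $|X|$. For zero-freeness this cannot be avoided: Dobrushin and Martirosyan \cite{DM88} showed that it fails arbitrarily close to the origin for subexponential weights, and hence in every $\BB_\alpha$. We keep the alternation of \cite{BR19}, but apply it to infinitesimal angles. The product of cosines then gives way to a sum of squares, which can be controlled for sets of any size.

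\sub{(1.5) Absolutely summable interactions}
Theorem 1.3 shows that $\BB_0$ has no uniqueness region around the origin. It does have one if we ask only for translation invariant Gibbs measures. For $0\le\varepsilon<\ln(3/2)\approx0.405$, let
$$K(\varepsilon)=\frac{e^\varepsilon(2-e^\varepsilon)}{3-2e^\varepsilon}.$$

\begin{claim}{(1.6) Theorem}
Let $\Phi,\Psi\in\BB_0$ satisfy $\|\Phi\|_0,\|\Psi\|_0\le\varepsilon<\ln(3/2)$, and let $\nu$ and $\nu'$ be translation invariant Gibbs measures of $\Phi$ and $\Psi$ respectively. If $f$ depends only on the spins in a finite set $S$, then
$$\Bigl|\int f\,d\nu-\int f\,d\nu'\Bigr|\ \le\ K(\varepsilon)\,|S|\,\|f\|\,\|\Phi-\Psi\|_0 .$$
In particular, $\Phi$ has at most one translation invariant Gibbs measure.
\end{claim}

Hence the interaction of Theorem 1.3 breaks the translation symmetry at all sufficiently high temperatures. Theorem 1.6 is a consequence of the following inequality.

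\begin{claim}{(1.7) Theorem}
Let $V$ be finite and let $\|\Phi\|_0\le\varepsilon<\ln(3/2)$. Denote by $P_if$ the conditional expectation of $f$ under the Gibbs measure, given all spins other than $\sigma_i$. Then for every $f$,
$$\Var_\Phi f\ \le\ K(\varepsilon)\sum_{i\in V}\bigl\langle (f-P_if)^2\bigr\rangle_\Phi\ \le\ \frac{K(\varepsilon)}4\sum_{i\in V}\delta_i(f)^2 .$$
\end{claim}

The perturbation lemma of Holley and Stroock \cite{HS87} gives such an inequality when the whole sum $\sum_X\|\Phi_X\|$ is bounded. Here we bound only the sum at each site. Criteria based on the Dobrushin matrix, or on the discrete Hessian of $H$ as in \cite{A+24}, deteriorate with $|X|$: for the single term $\varepsilon\sigma_1\cdots\sigma_k$ both matrices have norm of order $\varepsilon k$. We do not know the best constant in place of $\ln(3/2)$. The Curie--Weiss model shows that it is at most $1$.

\medskip\noindent\emph{Organization.}
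Section 2 contains applications of Theorems 1.6 and 1.7. We prove Theorem 1.2 in Section 3, Theorems 1.7 and 1.6 in Section 4, and Theorem 1.3 in Section 5. In Sections 3 and 4 we use the following identity, obtained by differentiating in $t$. If $\Phi$ and $\Phi'$ are interactions on a finite set, with sums $H$ and $H'$, then
\begin{equation}
\langle f\rangle_{\Phi'}-\langle f\rangle_\Phi=\int_0^1\Cov_{(1-t)\Phi+t\Phi'}(f,\ H'-H)\,dt . \tag{1.8}
\end{equation}

\section{Applications}

\sub{(2.1) Differentiability of the pressure}
Suppose that the spin space is finite. The \emph{pressure} of $\Phi\in\BB_0$ is the limit of $|\Lambda|^{-1}\ln Z$ along growing cubes $\Lambda$, with any boundary conditions. It is a continuous convex function on $\BB_0$, and its tangent functionals at $\Phi$ are exactly the maps
$$\Theta\longmapsto\sum_{X\ni0}\frac1{|X|}\int\Theta_X\,d\nu ,$$
where $\nu$ is a translation invariant Gibbs measure of $\Phi$, see Chapter 16 of \cite{Ge11}. By Theorem 1.6, on the ball of radius $\varepsilon<\ln(3/2)$ the tangent functional is unique, and the tangent functionals at $\Phi$ and $\Psi$ differ in norm by at most $K(\varepsilon)\|\Phi-\Psi\|_0$. Hence the pressure is Fr\'echet differentiable, with a Lipschitz derivative, on that ball. In other words, there is no first order phase transition near the origin of $\BB_0$. In the smaller space $\BB_1$, Gross \cite{Gr81} proved that the pressure is twice differentiable in the Dobrushin region.

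\sub{(2.2) Approximating partition functions}
Let $|V|=n$ and let each $\mu_i$ be the uniform measure on at most $q$ points. We fix $\varepsilon<\ln(3/2)$ and assume that $\|\Phi\|_0\le\varepsilon$ and that we can evaluate $H$. A step of the \emph{Glauber dynamics} picks a uniformly random site and resamples its spin conditionally on the others. The transition operator $n^{-1}\sum_iP_i$ is positive semidefinite, and by Theorem 1.7 its spectral gap is at least $1/(nK(\varepsilon))$.

Since $\|H\|\le n\varepsilon$, the density of $\mu$ with respect to the Gibbs measure is at most $e^{2n\varepsilon}\le e^n$. Therefore the chain started from $\mu$ is within total variation distance $\zeta$ of the Gibbs measure after
$$\bigl\lceil K(\varepsilon)\,n\,(n+\ln\zeta^{-1})\bigr\rceil$$
steps. The same holds for $t\Phi$ with $0\le t\le1$. Now,
$$Z=\prod_{l=0}^{n-1}\bigl\langle e^{H/n}\bigr\rangle_{l\Phi/n}\qquad\text{and}\qquad \frac23\le e^{H/n}\le\frac32 .$$
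Estimating each factor by a sample mean, we approximate $Z$ within relative error $\zeta$, with probability at least $3/4$, in time polynomial in $n$, $q$ and $1/\zeta$.

The algorithms of \cite{Ba17} and \cite{Ba24} are deterministic and allow complex interactions, but for interacting sets of size $k$ they need a strength of order $1/\sqrt k$ at each site. For real interactions, we see that the dependence on $k$ can be removed.

\sub{(2.3) Edge-coloring models on graphs of unbounded degree}
Let $(U,E)$ be a graph. For each vertex $u$, let $h_u$ be a positive function, which we can evaluate, of the colors of the edges at $u$. The sum
\begin{equation}
\sum_{\sigma:\,E\to\{1,\dots,q\}}\ \prod_{u\in U}h_u(\sigma) \tag{2.3.1}
\end{equation}
is known as an edge-coloring partition function, a Holant sum, or the contraction of a tensor network. For graphs of maximum degree $\Delta$, zero-free regions and the resulting algorithms are known when $|h_u-1|=O(1/\Delta)$ \cite{Re18}, \cite{PR17}, and when $|h_u-1|=O(1/\sqrt\Delta)$ \cite{Ba24}.

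Suppose only that
$$\max h_u\le1.49\,\min h_u\qquad\text{for all}\quad u\in U .$$
After rescaling $h_u$, we have $\|\ln h_u\|\le\frac12\ln1.49$. We take the edges as sites. Each site appears in at most two of the terms $\ln h_u$, so $\|\Phi\|_0\le\ln1.49$. By Section 2.2, the sum (2.3.1) admits a fully polynomial randomized approximation scheme on all graphs, whatever their degrees.

\section{Fixing one spin at a time}

\sub{(3.1) Admissible pairs}
Until Section 3.3, the set $V$ is finite. We fix non-negative numbers $c_{X,i}$ for $i\in X\subset V$ and $g_i$ for $i\in V$. A pair $(\Phi,G)$ of an interaction and a function is \emph{admissible} if
$$\delta_i(\Phi_X)\le c_{X,i}\quad\text{for all }\ i\in X\subset V\qquad\text{and}\qquad\delta_i(G)\le g_i\quad\text{for all }\ i\in V.$$
These conditions are convex in $\Phi$.

Let $\tau$ be an assignment of values to some of the spins. We denote by $G^\tau$ and $\Phi^\tau$ the results of substituting these values, and regard them as defined on the original configuration space. If $(\Phi,G)$ is admissible, then so is $(\Phi^\tau,G^{\tau'})$ for any assignments $\tau,\tau'$. Moreover, $\langle G^\tau\rangle_{\Phi^\tau}$ is the conditional expectation of $G$ given $\tau$ under the Gibbs measure of $\Phi$. We define
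$$\theta_i=\sup\ \bigl|\langle G^\tau\rangle_{\Phi^\tau}-\langle G^{\tau'}\rangle_{\Phi^{\tau'}}\bigr| ,$$
where the supremum is over all admissible pairs and all assignments $\tau,\tau'$ of the single spin $\sigma_i$. Any two values of $G$ differ by at most $\sum_jg_j$, so $\theta_i$ is finite. For $S\subset V$, let
$$\theta(S)=\Bigl(\sum_{j\in S}\theta_j^2\Bigr)^{1/2}.$$

To see the connection with \cite{BR19}, give $H$ a small imaginary part $tG$. To first order in $t$, the argument of the partition function with $\tau$ substituted is $t\langle G^\tau\rangle_{\Phi^\tau}$. Thus $t\theta_i$ plays the role of the angle attached there to the $i$-th variable.

\begin{claim}{(3.2) Lemma}
If $(\Phi,G)$ is admissible and $f$ depends only on the spins in $S$, then
\begin{equation}
|\Cov_\Phi(f,G)|\le\tfrac12\|f\|\,\theta(S). \tag{3.2.1}
\end{equation}
Furthermore, for all $i\in V$,
\begin{equation}
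\theta_i\le g_i+\frac12\sum_{X\ni i}c_{X,i}\ \theta(X\setminus\{i\}). \tag{3.2.2}
\end{equation}
\end{claim}

\begin{proof}
Let $S=\{j_1,\dots,j_k\}$, and let $M_l$ be the conditional expectation of $G$ given $\sigma_{j_1},\dots,\sigma_{j_l}$. Then $M_0,\dots,M_k$ is a martingale and $M_0$ is constant. Substituting values for the first $l-1$ of these spins produces an admissible pair. Hence, with those values fixed, $M_l$ ranges over an interval of length at most $\theta_{j_l}$, and its conditional variance is at most $\theta_{j_l}^2/4$. Martingale increments are orthogonal, so $\Var_\Phi M_k\le\theta(S)^2/4$. Since $\Cov_\Phi(f,G)=\Cov_\Phi(f,M_k)$, the Cauchy--Schwarz inequality gives (3.2.1).

Next, let $\tau,\tau'$ be assignments of $\sigma_i$. We have $\|G^{\tau'}-G^\tau\|\le g_i$, so
$$\bigl|\langle G^{\tau'}\rangle_{\Phi^{\tau'}}-\langle G^\tau\rangle_{\Phi^{\tau'}}\bigr|\le g_i .$$
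Let $\Phi(t)=(1-t)\Phi^\tau+t\Phi^{\tau'}$. By (1.8),
$$\langle G^\tau\rangle_{\Phi^{\tau'}}-\langle G^\tau\rangle_{\Phi^\tau}=\sum_{X\ni i}\int_0^1\Cov_{\Phi(t)}\bigl(\Phi_X^{\tau'}-\Phi_X^\tau,\ G^\tau\bigr)\,dt .$$
The pair $(\Phi(t),G^\tau)$ is admissible. The function $\Phi_X^{\tau'}-\Phi_X^\tau$ depends only on the spins in $X\setminus\{i\}$ and has norm at most $c_{X,i}$. Applying (3.2.1) to each term and taking the supremum, we get (3.2.2).
\end{proof}

\sub{(3.3) Proof of Theorem 1.2}
Let $\Lambda\subset V$ be finite. We apply Lemma 3.2 on $\Lambda$, with
$$c_{Y,i}=\sum_{X:\ X\cap\Lambda=Y}\delta_i(\Phi_X)\qquad\text{and}\qquad g_i^\Lambda=2\sum_{X\ni i,\ X\not\subset\Lambda}\delta_i(\Phi_X).$$
Denote the resulting numbers by $\theta_i^\Lambda$, and put $\theta_i^\Lambda=0$ for $i\notin\Lambda$. Then (3.2.2) reads
\begin{equation}
\theta^\Lambda_i\le g^\Lambda_i+\frac12\sum_{X\ni i}\delta_i(\Phi_X)\ \theta^\Lambda(X\setminus\{i\})\qquad\text{for}\quad i\in\Lambda . \tag{3.3.1}
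\end{equation}
Each set contributing to $g_i^\Lambda$ has at least two elements, so $g_i^\Lambda\le4\kappa$. Also, $\theta^\Lambda(X\setminus\{i\})\le\sqrt{|X|-1}\,\max_j\theta^\Lambda_j$. Hence (3.3.1) gives
$$\max_j\theta_j^\Lambda\le\frac{4\kappa}{1-\kappa}.$$

Let $\Lambda$ increase to $V$ along a sequence, and let $\bar\theta_i=\limsup\theta_i^\Lambda$. For each fixed $i$ we have $g_i^\Lambda\to0$. The terms of the sum in (3.3.1) are dominated by those of a convergent series that does not depend on $\Lambda$, so we may pass to the upper limit term by term. We obtain $\sup_i\bar\theta_i\le\kappa\sup_i\bar\theta_i<\infty$, and therefore
\begin{equation}
\theta_i^\Lambda\longrightarrow0\qquad\text{for every}\quad i\in V . \tag{3.3.2}
\end{equation}

Now let $f$ depend only on the spins in a finite set $S\subset\Lambda$, and let $\omega,\omega'$ be configurations outside of $\Lambda$. Put
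$$G=\sum_{Y}\bigl(\Phi_Y^{\Lambda,\omega'}-\Phi_Y^{\Lambda,\omega}\bigr).$$
The terms $\Phi_X$ with $X\subset\Lambda$ cancel, so $\delta_i(G)\le g_i^\Lambda$. Thus $G$ forms an admissible pair with every convex combination of $\Phi^{\Lambda,\omega}$ and $\Phi^{\Lambda,\omega'}$. By (1.8) and (3.2.1),
$$\bigl|\langle f\rangle_{\Phi^{\Lambda,\omega'}}-\langle f\rangle_{\Phi^{\Lambda,\omega}}\bigr|\le\tfrac12\|f\|\,\theta^\Lambda(S).$$
If $\nu$ and $\nu'$ are Gibbs measures, we integrate over $\omega$ with respect to $\nu$ and over $\omega'$ with respect to $\nu'$. By (3.3.2), we get $\int f\,d\nu=\int f\,d\nu'$. Since $S$ and $f$ are arbitrary, $\nu=\nu'$. \qed

\section{Proofs of Theorems 1.6 and 1.7}

We obtain Theorem 1.7 from an operator inequality $L^2\ge\gamma L$ for a suitable generator $L$. Comparing $\langle (Lf)^2\rangle$ with a reweighted sum that is visibly non-negative is the Bochner method of Boudou, Caputo, Dai Pra and Posta \cite{B+06}. What we add is a way to bound the error of this comparison: it is a combination of the same squares for subsets of sites, and we estimate all of these together.

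\sub{(4.1) A generator}
Let $V$ be finite and $\|\Phi\|_0\le\varepsilon<\ln(3/2)$. We drop the subscript $\Phi$ and allow $f$ to be any square integrable function. Let $E_i$ denote integration over $\sigma_i$ with respect to $\mu_i$, and let $D_if=f-E_if$. We define
$$H_i=\sum_{X\ni i}\Phi_X,\qquad H_{ij}=\sum_{X\ni i,j}\Phi_X,\qquad L_if=e^{-H_i}D_if,\qquad L_S=\sum_{i\in S}L_i ,$$
so that $H_{ii}=H_i$, and we write $L=L_V$. Since $H-H_i$ does not depend on $\sigma_i$,
\begin{equation}
\langle g\,L_if\rangle=\frac1Z\int e^{H-H_i}\,(D_ig)(D_if)\,d\mu . \tag{4.1.1}
\end{equation}
Hence $L$ is a bounded, self-adjoint and positive semidefinite operator on the $L^2$ space of the Gibbs measure. Its kernel consists of the functions with $D_if=0$ for all $i$, that is, of the constants.

\begin{claim}{(4.2) Lemma}
Let $\eta=e^\varepsilon-1<1/2$. Then for every $f$,
$$\bigl\langle(Lf)^2\bigr\rangle\ \ge\ \frac{1-2\eta}{1-\eta}\ \langle f\,Lf\rangle .$$
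\end{claim}

\begin{proof}
For $i,j\in V$ and $S\subset V$, let
$$b_{ij}=\bigl\langle e^{H_{ij}}(L_if)(L_jf)\bigr\rangle,\qquad b(S)=\sum_{i,j\in S}b_{ij},\qquad q(S)=\bigl\langle(L_Sf)^2\bigr\rangle .$$
The function $W=H-H_i-H_j+H_{ij}$ is the sum of $\Phi_X$ over the sets containing neither $i$ nor $j$. Therefore $D_i$ and $D_j$ are commuting orthogonal projections in $L^2(e^W\mu)$, and
$$b_{ij}=\frac1Z\int e^W(D_if)(D_jf)\,d\mu=\frac1Z\int e^W(D_iD_jf)^2\,d\mu\ \ge\ 0 .$$
By (4.1.1) we have $b_{ii}=\langle f\,L_if\rangle$, so
\begin{equation}
b(V)\ge\langle f\,Lf\rangle . \tag{4.2.1}
\end{equation}

We expand $e^{H_{ij}}$ into a power series. A product $\Phi_{X_1}\cdots\Phi_{X_k}$ appears in $H_{ij}^k$ exactly when both $i$ and $j$ lie in $X_1\cap\dots\cap X_k$. Summing over $i,j\in S$, we get
$$b(S)=q(S)+\sum_{k\ge1}\frac1{k!}\sum_{X_1,\dots,X_k}\Bigl\langle\Phi_{X_1}\cdots\Phi_{X_k}\,\bigl(L_{S\cap X_1\cap\dots\cap X_k}f\bigr)^2\Bigr\rangle .$$
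Consequently,
\begin{equation}
|q(S)-b(S)|\le\sum_{Y\subset V}\rho(Y)\,q(S\cap Y), \tag{4.2.2}
\end{equation}
where
$$\rho(Y)=\sum_{k\ge1}\frac1{k!}\sum_{X_1\cap\dots\cap X_k=Y}\|\Phi_{X_1}\|\cdots\|\Phi_{X_k}\| .$$

For a non-negative function $a$ on the subsets of $V$, call $\max_i\sum_{S\ni i}a(S)$ the \emph{load} of $a$. The load of $\rho$ is at most $\eta$, because
$$\sum_{Y\ni i}\rho(Y)=\sum_{k\ge1}\frac1{k!}\Bigl(\sum_{X\ni i}\|\Phi_X\|\Bigr)^k\le e^\varepsilon-1 .$$
Let $Q$ be the supremum of $\sum_Sa(S)q(S)$ over all $a$ of load at most $1$. It is finite, since $q(\emptyset)=0$ and $a(S)\le1$ for $S\neq\emptyset$.

Suppose that $a$ has load at most $1$. As all $b_{ij}$ are non-negative,
$$\sum_Sa(S)\,b(S)=\sum_{i,j}b_{ij}\sum_{S\ni i,j}a(S)\le b(V).$$
The function $a'(T)=\sum_{S\cap Y=T}a(S)\rho(Y)$ has load at most $\eta$, since
$$\sum_{T\ni i}a'(T)=\Bigl(\sum_{S\ni i}a(S)\Bigr)\Bigl(\sum_{Y\ni i}\rho(Y)\Bigr).$$
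Multiplying (4.2.2) by $a(S)$ and summing, we obtain
$$\sum_Sa(S)\,q(S)\le b(V)+\sum_Ta'(T)\,q(T)\le b(V)+\eta Q .$$
Hence $Q\le b(V)/(1-\eta)$. Finally, (4.2.2) with $S=V$ gives
$$q(V)\ \ge\ b(V)-\eta Q\ \ge\ \frac{1-2\eta}{1-\eta}\,b(V),$$
and we conclude by (4.2.1).
\end{proof}

\sub{(4.3) Proof of Theorem 1.7}
Let
$$\gamma=\frac{1-2\eta}{1-\eta}=\frac{3-2e^\varepsilon}{2-e^\varepsilon}.$$
By Lemma 4.2, the operator $L^2-\gamma L$ is positive semidefinite, so $L$ has no spectrum in $(0,\gamma)$. Since the kernel of $L$ consists of the constants, $\gamma\Var f\le\langle f\,Lf\rangle$.

The function $P_if$ does not depend on $\sigma_i$, and $\|H_i\|\le\varepsilon$. Hence
$$E_i\bigl[(D_if)^2\bigr]\le E_i\bigl[(f-P_if)^2\bigr]\le e^\varepsilon E_i\bigl[e^{H_i}(f-P_if)^2\bigr].$$
By (4.1.1), it follows that $\langle f\,L_if\rangle\le e^\varepsilon\langle(f-P_if)^2\rangle$. As $K(\varepsilon)=e^\varepsilon/\gamma$, this proves the first inequality. The second holds because the variance of $f$ given all spins other than $\sigma_i$ is at most $\delta_i(f)^2/4$. \qed

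\sub{(4.4) Proof of Theorem 1.6}
We may assume that $S\ne\emptyset$. Let $\Lambda\subset\ZZ^d$ be a large cube, and let $F$ be the sum of the translates of $f$ by all vectors $z$ with $S+z\subset\Lambda$. There are $(1-o(1))|\Lambda|$ summands, and $\delta_i(F)\le2|S|\,\|f\|$ for all $i$. For $i\in\Lambda$, let
$$r_i=\sum_{X\ni i,\ X\not\subset\Lambda}\bigl(\|\Phi_X\|+\|\Psi_X\|\bigr)\le2\varepsilon .$$
By translation invariance, $r_i$ tends to $0$ uniformly as the distance from $i$ to the complement of $\Lambda$ grows. Hence $\sum_{i\in\Lambda}r_i^2=o(|\Lambda|)$.

Given configurations $\omega,\omega'$ outside of $\Lambda$, let $G=\sum_Y\bigl(\Psi_Y^{\Lambda,\omega'}-\Phi_Y^{\Lambda,\omega}\bigr)$. Then $\delta_i(G)\le2\|\Phi-\Psi\|_0+2r_i$. Every convex combination $\Theta$ of $\Phi^{\Lambda,\omega}$ and $\Psi^{\Lambda,\omega'}$ satisfies $\|\Theta\|_0\le\varepsilon$. By Theorem 1.7,
$$\Var_\Theta F\le K(\varepsilon)|\Lambda|\,|S|^2\|f\|^2\quad\text{and}\quad\Var_\Theta G\le K(\varepsilon)|\Lambda|\bigl(\|\Phi-\Psi\|_0+o(1)\bigr)^2 ,$$
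uniformly in $\omega$, $\omega'$ and $\Theta$. By (1.8) and the Cauchy--Schwarz inequality,
$$\bigl|\langle F\rangle_{\Psi^{\Lambda,\omega'}}-\langle F\rangle_{\Phi^{\Lambda,\omega}}\bigr|\le K(\varepsilon)\,|\Lambda|\,|S|\,\|f\|\bigl(\|\Phi-\Psi\|_0+o(1)\bigr).$$
We integrate over $\omega$ with respect to $\nu$ and over $\omega'$ with respect to $\nu'$. Both measures are translation invariant, so dividing by $|\Lambda|$ and letting $\Lambda$ grow completes the proof. \qed

\section{Non-uniqueness at every temperature}

It suffices to prove Theorem 1.3 for $d=1$. For larger $d$, we put a copy of the interaction on each line parallel to the first coordinate axis and take products of Gibbs measures.

\sub{(5.1) The idea of the construction}
Without translation invariance, examples are easy to find. Take a rooted tree in which each vertex $v$ has a large odd number $k$ of children. Attach to $v$ the term $\lambda\sigma_v\operatorname{Maj}_v$, where $\operatorname{Maj}_v$ is the majority of the spins of the children and $\tanh\lambda=4/\sqrt k$. If all spins at some depth are set to $1$, the remaining ones can be generated level by level towards the root, independently within a level. When the children have mean at least $2/\sqrt k$, Hoeffding's inequality shows that $\operatorname{Maj}_v$ has mean at least $1-2e^{-2}>1/2$, and so $\sigma_v$ has mean at least $2/\sqrt k$. Thus the root remembers the boundary condition at any depth. In particular, the weight $\sqrt{|X|-1}$ in (1.2.1) cannot be replaced by any weight that is $o(\sqrt{|X|})$.

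On $\ZZ$, a term on $k$ sites comes with $k$ translates through each site, so each translate can only have strength about $\lambda/k$. We make the translates cooperate. Each of them decodes, from weakly biased spins, a message that tells it \emph{which} site to push and in which direction. Along a sparse tree of sites, the messages are arranged so that all $k$ translates that can push a given site do so, and together they exert a field $\lambda$. Every generation of the tree has its own scale, and local patterns keep the scales from interfering. The use of votes on a sequence of growing scales goes back to the example of Bramson and Kalikow \cite{BK93} for one-sided chains.

\sub{(5.2) Slots}
Let $\sigma\in\{-1,1\}^{\ZZ}$ and $n\ge2$. We say that $z\in\ZZ$ is an \emph{$n$-slot} if
$$\sigma_{z-n-2}=\sigma_{z-1}=\sigma_{z+1}=-1\qquad\text{and}\qquad\sigma_{z-n-1}=\dots=\sigma_{z-2}=1 .$$
These $n+3$ sites, which do not include $z$, form the \emph{frame} of the slot. A site is an $n$-slot for at most one $n$. We put $\xi_n(z)=\sigma_z$ if $z$ is an $n$-slot, and $\xi_n(z)=0$ otherwise.

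\begin{claim}{(5.3) Lemma}
If $z$ is an $n$-slot, then flipping $\sigma_z$ changes the sign of $\xi_n(z)$ and does not change $\xi_{n'}(z')$ for any $(n',z')\ne(n,z)$.
\end{claim}

\begin{proof}
The site $z$ is an $n$-slot both before and after the flip. So it is enough to check that a slot $z$ never lies in the frame of another slot $z'$. Both neighbors of $z$ have spin $-1$, while every site in the frame of $z'$, except possibly $z'+1$, has a neighbor with spin $1$. The case $z=z'+1$ is impossible too, because $\sigma_{z-2}=1$ and $\sigma_{z'-1}=-1$.
\end{proof}

\sub{(5.4) The interaction}
For $n\ge2$, let
$$\lambda_n=2^{-n^3},\qquad s_n=4^{(n+2)^3},\qquad k_n=4^{(n+3)^3}.$$
Comparing exponents, we have
\begin{equation}
\frac{2\lambda_ns_n}{k_n}\le\lambda_{n+1}\qquad\text{and}\qquad s_n\lambda_{n+1}^2\ge4^{3n^2}. \tag{5.4.1}
\end{equation}
We define spacings by $A_2=1$, $B_n=(k_n+1)A_n$ and $A_{n+1}=(s_n+1)B_n$.

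A \emph{message} of level $n$ is a pair $w=(a,b)$ with $a\in\{1,\dots,k_n\}$ and $b\in\{-1,1\}$. To each message we assign a codeword $c(w)\in\{-1,1\}^{s_n}$, so that distinct messages of level $n$ get codewords differing in at least $s_n/4$ coordinates. A greedy choice works, since a Hamming ball of radius $s_n/4$ contains at most an $e^{-s_n/8}$ fraction of all vectors, and $2k_n\le 2s_n^2\le e^{s_n/8}$.

For $y\in\ZZ$, let $w_n(y)$ be the message $w$ of level $n$ that maximizes
$$\sum_{t=1}^{s_n}c_t(w)\ \xi_{n+1}(y+tB_n),$$
with ties broken according to a fixed order of the messages. The \emph{term of level $n$ at $y$} is
$$\phi_{n,y}=\frac{\lambda_n}{k_n}\ b\ \xi_n(y-aA_n),\qquad\text{where}\quad(a,b)=w_n(y).$$
It depends only on the spins in a set $X_n+y$, where
$$|X_n|\le(n+4)k_n+(n+5)s_n\le(2n+10)k_n .$$
Let $\Phi_X$ be the sum of the terms $\phi_{n,y}$ with $X_n+y=X$. Then $\Phi$ is translation invariant, and for $0\le\alpha<1/2$,
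\begin{equation}
\|\Phi\|_\alpha\le\sum_{n\ge2}\frac{\lambda_n}{k_n}|X_n|^{1+\alpha}\le\sum_{n\ge2}(2n+10)^2\ 2^{-n^3+2\alpha(n+3)^3}<\infty . \tag{5.4.2}
\end{equation}

\sub{(5.5) The tree}
We fix $\beta>0$, a level $m\ge2$ and a sign $b_*\in\{-1,1\}$. For $n\ge m$ we define sets of sites $T_n\subset[0,A_n)$ and signs $b_n:T_n\to\{-1,1\}$, starting with $T_m=\{0\}$ and $b_m(0)=b_*$. Given $T_n$ and $b_n$, let
\begin{align*}
Y_n&=\{x+aA_n:\ x\in T_n,\ 1\le a\le k_n\}\subset[0,B_n),\\
T_{n+1}&=\{y+tB_n:\ y\in Y_n,\ 1\le t\le s_n\}\subset[0,A_{n+1}).
\end{align*}
In both lines the representation is unique, so we may set
$$\bar w_n(x+aA_n)=\bigl(a,\ b_n(x)\bigr)\qquad\text{and}\qquad b_{n+1}(y+tB_n)=c_t\bigl(\bar w_n(y)\bigr).$$
We think of $\bar w_n(y)$ as the message intended for $y$. Note that $|Y_n|\le k_n^{2n}$. Let $R_n$ be the event that $w_n(y)=\bar w_n(y)$ for all $y\in Y_n$. It is determined by finitely many of the values $\xi_{n+1}(z)$.

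For $N>m$, let $\Phi^N$ be the interaction made of the terms $\phi_{n,y}$ with $2\le n<N$ and $y\in\ZZ$, together with the terms
\begin{equation}
\lambda_N\,b_N(x)\,\xi_N(x)\qquad\text{for}\quad x\in T_N . \tag{5.5.1}
\end{equation}
Each site takes part in at most $N+4$ of the terms (5.5.1). By the convergence of the series in (5.4.2), we have $\|\Phi^N-\Phi\|_0\to0$ as $N\to\infty$, and $\|\Phi^N\|_0\le C$ for an absolute constant $C$. Let $\nu_N$ be a Gibbs measure of $\beta\Phi^N$.

\begin{claim}{(5.6) Lemma}
There are numbers $\pi_n$, depending only on $n$ and $\beta$, such that $\sum_n\pi_n<\infty$ and
$$\nu_N(R_{n+1}\setminus R_n)\le\pi_n\qquad\text{for}\quad m\le n<N .$$
Here, for $n+1=N$, the event $R_{n+1}$ is replaced by the whole configuration space.
\end{claim}

\begin{proof}
We fix $y\in Y_n$ and a message $w\ne\bar w_n(y)$. Let $I\subset T_{n+1}$ be the set of sites $y+tB_n$ with $c_t(w)\ne c_t(\bar w_n(y))$, so that $|I|\ge s_n/4$. If $w_n(y)=w$, then
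\begin{equation}
\sum_{z\in J}b_{n+1}(z)\,\sigma_z\le0, \tag{5.6.1}
\end{equation}
where $J$ is the random set of $(n+1)$-slots in $I$.

First, we show that $J$ is likely to be large. Given all other spins, a spin takes either value with probability at least $p=(1+e^{2\beta C})^{-1}$. Since $B_n\ge n+5$, the frames of level $n+1$ of the sites of $I$ are disjoint from each other and from $I$. Given all spins outside of one frame, that frame shows the required pattern with probability at least $p^{n+4}$. Hence $|J|$ stochastically dominates a binomial random variable with mean at least $2u_n$, where $u_n=s_np^{n+4}/8$. By the Chernoff bound,
$$\nu_N\bigl(|J|<u_n\bigr)\le e^{-u_n/4}.$$

Next, we condition on $J$ and on all spins outside of $J$. As $J$ is determined by the spins outside of $I$, the spins in $J$ then follow the finite volume Gibbs measure. By Lemma 5.3, the conditioning determines whether $R_{n+1}$ occurs. Suppose that it does.

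Let $z\in J$ and $b=b_{n+1}(z)$. We change $\sigma_z$ from $-b$ to $b$, keeping the other spins in $J$ at arbitrary values. By Lemma 5.3, only the terms involving $\xi_{n+1}(z)$ are affected, and they are of two kinds.
\begin{enumerate}
\item If $n+1<N$, there are the terms of level $n+1$ at the points $z+aA_{n+1}$ with $1\le a\le k_{n+1}$. These points lie in $Y_{n+1}$ and, on $R_{n+1}$, decode the messages $(a,b)$. So these terms add up to $\lambda_{n+1}b\,\sigma_z$. If $n+1=N$, we get the same contribution from (5.5.1). In both cases it increases by $2\lambda_{n+1}$.
\item There are the $s_n$ terms of level $n$ at the points $z-tB_n$. Each of them changes by at most $2\lambda_n/k_n$, so by (5.4.1) their sum changes by at most $\lambda_{n+1}$.
\end{enumerate}
Thus, given all other spins, the odds of $\sigma_z=b$ are at least $e^{\beta\lambda_{n+1}}$. It follows that the variables $b_{n+1}(z)\sigma_z$, $z\in J$, stochastically dominate independent signs with mean $v_n=\tanh(\beta\lambda_{n+1}/2)$. By Hoeffding's inequality, the conditional probability of (5.6.1) is at most $e^{-|J|v_n^2/2}$.

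Summing over $y$ and $w$, we see that we can take
$$\pi_n=2k_n^{2n+1}\bigl(e^{-u_n/4}+e^{-u_nv_n^2/2}\bigr).$$
By (5.4.1), we have $u_n\ge u_nv_n^2\ge c\,p^n4^{3n^2}$ for some $c=c(\beta)>0$, whereas $\ln k_n^{2n+1}=O(n^4)$. Hence $\sum_n\pi_n<\infty$.
\end{proof}

\sub{(5.7) Proof of Theorem 1.3}
In view of (5.4.2), it remains to find two Gibbs measures of $\beta\Phi$. We choose $m$ so that $\sum_{n\ge m}\pi_n\le1/3$. By Lemma 5.6, we have $\nu_N(R_m)\ge2/3$ for all $N>m$.

Let $\nu$ be a weak limit point of the measures $\nu_N$. Since $\|\Phi^N-\Phi\|_0\to0$, for each finite $\Lambda$ the finite volume Gibbs measures of $\beta\Phi^N$ converge to those of $\beta\Phi$ uniformly in the boundary condition $\omega$, and the latter are continuous in $\omega$. Therefore $\nu$ is a Gibbs measure of $\beta\Phi$. The event $R_m$ depends on finitely many spins, so $\nu(R_m)\ge2/3$.

On $R_m$ we have $w_m(A_m)=(1,b_*)$. Hence the events $R_m$ constructed for $b_*=1$ and for $b_*=-1$ are disjoint, and no measure can give probability at least $2/3$ to both. The two choices of $b_*$ thus produce distinct Gibbs measures. \qed

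\end{document}
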